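\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal X_\Lambda}
\newcommand{\w}{\mathsf w}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The shape of Type II singularities]{The shape of Type II singularities under flows by sub-affine-critical powers of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed convex curves contracting by a power $\alpha<\frac13$ of their curvature. We prove that every solution with unbounded isoperimetric ratio converges to one curve, depending only on $\alpha$, once its length and width are rescaled by two different powers of the remaining time. This gives the exact blow-up rate of the curvature and shows that both tips converge to the translator. We prove the same for convex hypersurfaces of revolution moving by powers $\alpha<\frac1{n+2}$ of the Gauss curvature.
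\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_t=\partial\Omega_t\subset\R^{n+1}$, $0\le t<T$, be a maximal family of smooth closed hypersurfaces of positive curvature that solves the $\alpha$-Gauss curvature flow $X_t=-K^\alpha\nu$. It contracts to a point \cite{Ch85}, which we take as the origin. The limiting shape is a sphere if $\alpha>\frac1{n+2}$, and an ellipsoid if $\alpha=\frac1{n+2}$; see \cite{GH,An96,An03,AGN,BCD}. Throughout this paper, $0<\alpha<\frac1{n+2}$.

We call a solution \emph{eccentric} if the ratio of its circumradius to its inradius is unbounded as $t\to T$. For curves, Andrews \cite{An98,An02,An03} showed that non-eccentric solutions converge to shrinkers after rescaling, and he classified the shrinkers. He also showed that generic centrally symmetric curves give eccentric solutions. This leaves the problem of describing the singularity of an eccentric solution: its shape, its rate and its blow-up limit. We solve this problem for all convex curves, and for all convex hypersurfaces of revolution.

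Write $(x,y)\in\R^j\times\R^k$, where $(j,k)=(1,n)$ or $(n,1)$. The $x$-directions will be the long ones. Put
\[
D(\ell,w)(x,y)=(\ell x,wy),\qquad \alpha_1=2j\alpha,\qquad \alpha_2=1+(n-2j)\alpha .
\]

\begin{theorem}[Profile]\label{thm-profile}
There is exactly one pair $a,b>0$ with $\alpha_1a+\alpha_2b=1$ for which
\begin{equation}\label{eq-U}
\begin{gathered}
\det(-D^2U)=U^{k-1}(bU-a\,x\cdot DU)^{1/\alpha}\quad\text{in }B_1\subset\R^j,\\
U=0,\quad |DU|=\infty\quad\text{on }\partial B_1
\end{gathered}
\end{equation}
has a smooth, positive, radial, concave solution. This solution is unique, and $a<\frac1{1+n\alpha}<b$.
\end{theorem}

Let $P=\{(x,y):|x|\le1,\ |y|\le U(x)\}$.

\begin{theorem}[Eccentric singularities]\label{thm-main}
Let $\Sigma_t$ be an eccentric solution. If $n\ge2$, assume that it is a hypersurface of revolution; if $n=1$, no symmetry is assumed. Then, for one of the choices of $(j,k)$ and in suitable orthonormal coordinates, there are constants $L,C,\sigma>0$ such that the following hold as $t\to T$.
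\begin{enumerate}
\item[(a)] In the Hausdorff distance,
\[
\operatorname{dist}\Big(D\big(L(T-t)^a,\,L^{-\alpha_1/\alpha_2}(T-t)^b\big)^{-1}\Omega_t,\ P\Big)\le C(T-t)^\sigma .
\]
\item[(b)] Uniformly on $\Sigma_t$, with $\nu_x$ the $\R^j$-component of the normal,
\[
K^\alpha=aL\,(T-t)^{a-1}\big(|\nu_x|+o(1)\big).
\]
\item[(c)] If $j=1$, dilate $\Sigma_t$ by $(\max K)^{1/n}$ about the point with normal $\pm e_1$. The resulting hypersurfaces converge in $C^2_{loc}$ to the rotationally symmetric translator $K^\alpha=\pm\nu\cdot e_1$.
\end{enumerate}
\end{theorem}

Thus $\max K$ grows like $(T-t)^{-(1-a)/\alpha}$. This exceeds the Type I rate $(T-t)^{-n/(1+n\alpha)}$. The behavior is also stable.

\begin{corollary}\label{cor-open}
There is $\e_1=\e_1(n,\alpha)>0$ such that a convex curve, or a convex hypersurface of revolution, evolves to an eccentric solution if and only if the ratio of its inradius to its circumradius is below $\e_1$ at some time. In particular, Theorem \ref{thm-main} applies to a nonempty open set of initial data in each of these classes.
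\end{corollary}

Together with Andrews' results, this describes the singularity of every closed convex curve for every $\alpha>0$. We have no closed formula for $a$ and $b$, and we do not treat non-symmetric hypersurfaces when $n\ge2$.

The proof starts from an idea that B. Choi, K. Choi and S. Kim \cite[Theorem 3.8]{CCK}, building on Daskalopoulos and Savin \cite{DS}, used for Monge--Amp\`ere equations. If a section is very eccentric, then after an affine normalization the right-hand side nearly depends on one variable. The behavior of the limit equation then forces the eccentricity to double at a lower level. Theorem \ref{thm-unstable} is the parabolic version, with $T-t$ as the level. In \cite{CCK} this instability serves to exclude large eccentricity. Here large eccentricity does occur, and the limit equation has no explicit model solution. Our main step is a Liouville theorem for it (Theorem \ref{thm-liouville}). The limit equation has a scaling symmetry that fixes time. It produces a family of self-similar solutions that cross a given solution in a controlled way, and we slide this family.

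We close with some related work. Translators for $\alpha\le\frac12$ were studied in \cite{U,JW,CCK}, and those in $\R^3$ with $\alpha<\frac14$ were classified in \cite{CCK2}. Type II singularities of immersed curves are described in \cite{AV,LPT}. Exponents that are not fixed by scaling also occur in the extinction of radial fast diffusion \cite{GP}. Our use of sign changes follows \cite{Ma,Ang,DGM}, and the passage from convergence to a rate follows \cite{AA}. We have not been able to consult the recent preprint \cite{AR}. Its title suggests that it concerns affinely rescaled flows, so we claim no priority for the limit equation or for the existence of its self-similar solution.

\section{Preliminary}

Put $m=1/\alpha$ and $\beta=m-n-2>0$. We write $u\approx v$ if $cv\le u\le Cv$. A constant is \emph{universal} if it depends only on $n$ and $\alpha$.

Let $h(\xi,t)$ be the support function of $\Omega_t$, let $V=-h_t$, and let $S=\det(\nabla^2h+hI)=1/K$. Extend $h$ and $V$ with homogeneity $1$, and $S$ with homogeneity $-n-2$. The flow then reads $S=|\xi|^\beta V^{-m}$. For an invertible matrix $A$ and $\tau>0$, the bodies $A^{-1}\Omega_{t_0+\tau s}$ have
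\begin{equation}\label{eq-affine}
\tilde h=h(A^{-T}\xi),\qquad \tilde V=\tau V(A^{-T}\xi),\qquad \tilde S=(\det A)^{-2}S(A^{-T}\xi).
\end{equation}
If $w$ is the least singular value of $A$ and $\tau^m=(\det A)^2w^\beta$, then on $\Sp^n$
\begin{equation}\label{eq-f}
\tilde S=f\tilde V^{-m},\qquad |\xi\cdot e|^\beta\le f:=|wA^{-T}\xi|^\beta\le1
\end{equation}
for a unit vector $e$. We call this $\tau$ the \emph{time unit} of $A$.

We use Chow's Harnack inequality \cite{Ch91}:
\begin{equation}\label{eq-harnack}
t\mapsto t^{\frac{n\alpha}{1+n\alpha}}V(\xi,t)\quad\text{is nondecreasing.}
\end{equation}
We also note that if $\phi>0$ has bounded Lipschitz norm on $\Sp^n$, then
\begin{equation}\label{eq-int}
\int_{\Sp^n}|\xi\cdot e|^\beta\phi^{-m}\ge c\,(\min\phi)^{-2}.
\end{equation}
Indeed, $\phi\le2\min\phi$ on a ball of radius $c\min\phi$, and $\beta+n-m=-2$.

Let $A_t$ map the unit ball onto a translate of the John ellipsoid of $\Omega_t$, and let $\tau(t)$ be its time unit.

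\begin{proposition}\label{prop-speed}
With universal constants, $T-t\ge c\,\tau(t)$ for all $t$. For $t\ge\frac34T$ we have $T-t\approx\tau(t)$, $B_c\subset A_t^{-1}\Omega_t\subset B_C$, and
\begin{equation}\label{eq-speed}
\Lambda^{-1}h\le(T-t)V\le\Lambda h .
\end{equation}
\end{proposition}

\begin{proof}
Normalize by $A_t$ and $\tau(t)$. The body $\tilde\Omega=A_t^{-1}\Omega_t$ contains a unit ball. Since $f\le1$, this ball stays inside when it moves by the $\alpha$-Gauss curvature flow. Hence $T-t\ge c\,\tau(t)$.

Let $T/2\le t<t'<T$, $\vartheta=(t'-t)/\tau(t)$ and $z\in A_t^{-1}\Omega_{t'}$. By \eqref{eq-harnack},
\begin{equation}\label{eq-displace}
\tfrac12(t'-t)V(t)\le h(t)-h(t')\le2(t'-t)V(t').
\end{equation}
Thus $\tilde V\le2(\tilde h-z\cdot\xi)/\vartheta$. The area of $\partial\tilde\Omega$ is bounded, so \eqref{eq-f} and \eqref{eq-int} give
\[
\vartheta^m\le C\operatorname{dist}(z,\partial\tilde\Omega)^2 .
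\]
Taking $z=0$ and $t'\to T$, we get $T-t\le C\tau(t)$ and $\tilde h\ge c$. The same limit in \eqref{eq-displace} gives the upper bound in \eqref{eq-speed}. Taking $t'=(t+T)/2$, we get $h(t)-h(t')\ge c\,h(t')$. Then \eqref{eq-displace} gives the lower bound at time $t'$.
\end{proof}

By \eqref{eq-speed}, $h(t)\approx h(t')$ whenever $t,t'\ge\frac34T$ and $T-t\approx T-t'$.

From now on, all bodies are rotationally symmetric if $n\ge2$. The John ellipsoid then has two semi-axes $\ell\ge w$, and we choose $(j,k)$ so that $\ell$ belongs to the $x$-directions. We describe a body by its meridian curve, whose point with normal $(\cos\theta,\sin\theta)$ is
\[
x=h\cos\theta-h'\sin\theta,\qquad y=h\sin\theta+h'\cos\theta .
\]
The points with $\sin\theta=0$ are called the \emph{tips}. Let $r=h''+h$. Put $\chi=|\sin\theta|$ if $j=1$, and $\chi=|\cos\theta|$ if $j\ge2$. For $n\ge2$, the other principal radius and the distance to the axis are
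\[
\rho=\rho[h]:=h+h'\chi'/\chi,\qquad R=\rho\chi,\qquad\text{and}\quad R'=r\chi'.
\]
Terms involving $\rho$ or $R$ are absent when $n=1$.

The time unit of $D(\ell,w)$ is $\ell^{\alpha_1}w^{\alpha_2}$. With $\e=w/\ell$, equation \eqref{eq-f} becomes
\begin{equation}\tag{$E_\e$}
r\rho^{n-1}=f_\e V^{-m},\qquad f_\e=(\e^2\cos^2\theta+\sin^2\theta)^{\beta/2}.
\end{equation}
For $n\ge2$ we can integrate $(R^n)'=f_\e V^{-m}(\chi^n)'$ from the axis. So, for all $n$, if $V\approx1$ then
\begin{equation}\label{eq-radii}
r\approx f_\e^{1/k},\qquad \rho\approx r\ \text{ if }j=1,\qquad \rho\approx1\ \text{ if }j\ge2 .
\end{equation}

Let $G$ be the group of the maps $D(\ell,w)$ if $n\ge2$, and of the maps $(x,y)\mapsto(\ell x,\eta x+wy)$, $\eta\in\R$, if $n=1$. Here $\ell,w>0$ are arbitrary. Put $\tau(A)=\ell^{\alpha_1}w^{\alpha_2}$ for $A\in G$. By \eqref{eq-affine}, the limit equation $(E_0)$ is invariant under $\Omega_t\mapsto A^{-1}\Omega_{\tau(A)t}$.

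\begin{definition}
A \emph{solution of $(E_0)$} is a continuous family of convex bodies with the following properties. Each $h(\cdot,t)$ is $C^2$. Away from the tips, $h$ is smooth and satisfies $(E_0)$. On compact time intervals, $V$ lies between positive constants. We denote by $\X$ the set of solutions on $(-\infty,0)$ with
\begin{equation}\label{eq-X}
\Lambda^{-1}h\le|t|V\le\Lambda h .
\end{equation}
\end{definition}

Elements of $\X$ contract to the origin as $t\to0$.

\begin{lemma}\label{lem-compact}
Let $h_i$ solve $(E_{\e_i})$ and satisfy \eqref{eq-X} on $[-T_i,0)$, where $\e_i\ge0$, $\e_i\to0$, $T_i\to\infty$ and $h_i(\cdot,-1)\approx1$. Then a subsequence converges to an element of $\X$. The convergence is in $C^1(\Sp^1)$, locally uniformly in time, and it is smooth away from the tips.
\end{lemma}

\begin{proof}
On compact time intervals $h_i\approx V_i\approx1$, so \eqref{eq-radii} holds. Away from the tips, $h_t=-(f_\e/S)^\alpha$ is therefore a uniformly parabolic concave equation on $\Sp^n$, and the Evans--Krylov and Schauder estimates apply. In the limit $r\le Cf_0^{1/k}$, so $r$ is continuous at the tips.
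\end{proof}

\begin{lemma}\label{lem-normal}
For each element of $\X$ and each $t<0$, there is $A\in G$ with $\tau(A)=|t|$ and $B_c\subset A^{-1}\Omega_t\subset B_C$. The constants depend only on $n,\alpha,\Lambda$. If $\Omega_t$ is symmetric in $y$, then $A$ can be taken diagonal.
\end{lemma}

\begin{proof}
Choose $A\in G$ so that the John ellipsoid of $A^{-1}\Omega_t$ is a unit ball, and put $\vartheta=|t|/\tau(A)$. Then $\tilde S\approx\vartheta^mf_0\tilde h^{-m}$. The area bound and \eqref{eq-int} give $\vartheta^m\le C(\min\tilde h)^2$. Splitting the volume integral at $\tilde h=\delta$ gives
\[
c\le\int\tilde h\tilde S\le C\delta+C_\delta\vartheta^m .
\]
Hence $\vartheta\approx1$ and $\tilde h\approx1$. It remains to multiply $A$ by a constant.
\end{proof}

\section{Ancient solutions of the limit equation}

In this section we classify $\X$. We first construct one element.

\begin{lemma}\label{lem-exist}
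Problem \eqref{eq-U} has a solution for some $0<a<b$ with $\alpha_1a+\alpha_2b=1$. For any solution as in Theorem \ref{thm-profile}, $P_t=D(|t|^a,|t|^b)P$ belongs to $\X$ for some $\Lambda$.
\end{lemma}

\begin{proof}
We use the slope $p=|DU|$ as the variable. For $\gamma\in[0,1]$, consider
\[
\dot x=(p/x)^{j-1}y^{1-k}W^{-m},\qquad \dot y=-p\dot x,\qquad W=y+\gamma px,
\]
with $x(0)=0$ and $y(0)=1$. In integral form,
\[
x^j=j\int_0^pp^{j-1}y^{1-k}W^{-m},\qquad y=1-px+\int_0^px .
\]
The contraction principle gives a unique solution on a fixed interval $[0,p_0]$, continuous in $\gamma$. We continue it as long as $y>0$. Since $\dot y=-p\dot x$, we have $c\le x\le C$ for $p\ge p_0$. Also
\begin{equation}\label{eq-ydot}
\tfrac{d}{dp}\,y^k=-kp^jx^{1-j}W^{-m}.
\end{equation}

Let $J_-$ be the set of $\gamma\in(0,1]$ for which $y$ reaches zero at a finite $p$. Let $J_+$ be the set of those for which $y(\infty)>0$. The set $J_-$ is open, because near such a zero $(x,p)$ solves a regular system in the variable $y$. The set $J_+$ is open by \eqref{eq-ydot}, because $W\ge c\gamma p$ and $m>j+1$.

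If $\gamma$ is small, then $W\le2$ for $p\le c/\gamma$, so $\gamma\in J_-$ by \eqref{eq-ydot}. If $\gamma=1$, then $\dot W=x$ and $W\ge1$, and
\[
\tfrac{d}{dp}(x^jy^k)=p^{j-1}W^{-m}\big(jW-(n+1)p\dot W\big).
\]
Integrating by parts,
\[
x^jy^k=\frac{n+1}{m-1}\,p^jW^{1-m}+\frac{j\beta}{m-1}\int_0^pp^{j-1}W^{1-m}.
\]
Since $\beta>0$, this shows $1\in J_+$. Therefore some $\gamma\in(0,1)$ lies in neither set. For this $\gamma$ we have $y>0$, $y(\infty)=0$ and $x(\infty)<\infty$. Define $a,b$ by $a=\gamma b$ and $\alpha_1a+\alpha_2b=1$. After a suitable map $D(\ell,w)$, the graph of $y$ over $x$ solves \eqref{eq-U}.

For a graph $|y|=u(x,t)$, equation $(E_0)$ reads $\det(-D^2u)=u^{k-1}(-u_t)^m$. So $P_t$ solves $(E_0)$. At $t=-1$, its support function and speed are
\begin{equation}\label{eq-barV}
\bar h=x\cos\theta+y\sin\theta,\qquad \bar V=ax\cos\theta+by\sin\theta .
\end{equation}
Thus $\bar V$ is continuous and $\bar V\approx\bar h$. By \eqref{eq-radii}, $\bar h$ is $C^2$.
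\end{proof}

We fix the solution with $a<b$ just constructed. For $\lambda\in\R$, let $\bar h^\lambda$ be the support function of the solution
\[
P^\lambda_t=D(e^{\alpha_2\lambda}|t|^a,\,e^{-\alpha_1\lambda}|t|^b)P .
\]
We write $\bar h=\bar h^0$, and use bars for the other quantities of $P_t$.

\begin{lemma}\label{lem-sym}
If $n=1$, every element of $\X$ is symmetric in $y$ after a fixed shear in $G$.
\end{lemma}

\begin{proof}
Write $\Omega_t=\{-u_-\le y\le u_+\}$ over an interval $I_t$, whose interior contains $0$. The speeds $q_\pm=-\partial_tu_\pm=V/|\sin\theta|$ satisfy $q_\pm^m=-\partial_x^2u_\pm$. Hence
\begin{equation}\label{eq-q}
(q^m)_t=q_{xx}.
\end{equation}
In the normalized position of Lemma \ref{lem-normal}, the relation $|x'|\approx|\sin\theta|^{m-2}$ gives
\begin{equation}\label{eq-qbound}
q_\pm\approx\operatorname{dist}(x,\partial I_t)^{-1/(m-1)}.
\end{equation}

For $\kappa>1$, the function $q_+^\kappa(x,t)=\kappa^{2/(m-1)}q_+(\kappa x,t)$ also solves \eqref{eq-q}. The inequality
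\begin{equation}\label{eq-qcomp}
q_+^\kappa\ge q_-\quad\text{in }\kappa^{-1}I_t
\end{equation}
is invariant under $G$. By \eqref{eq-qbound}, it holds for all large $\kappa$, all $t$ and all elements of $\X$. Let $\bar\kappa\ge1$ be the least number such that this is true for all $\kappa>\bar\kappa$.

Suppose that $\bar\kappa>1$. Then \eqref{eq-qcomp} fails for some $\kappa_i\to\bar\kappa$ and some solutions, at points $(x_i,-1)$ in normalized position. By \eqref{eq-qbound}, $q_-(x_i,-1)\le C$, and hence $\kappa_ix_i$ stays away from $\partial I_{-1}$. Lemma \ref{lem-compact} gives an element of $\X$ for which \eqref{eq-qcomp} holds with $\kappa=\bar\kappa$ at all times, with equality at an interior point at $t=-1$. By the strong maximum principle, equality holds throughout $\bar\kappa^{-1}I_{-1}$. This is impossible, since only the left side is unbounded there.

So $q_+\ge q_-$, and $q_+=q_-$ by reflection. Then $u_+-u_-$ is affine in $x$ and independent of $t$. Letting $t\to0$ shows that it vanishes at $x=0$.
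\end{proof}

In the rest of this section, curves are symmetric in $y$. A body is then determined by $h$ on the interval $I$, where $I=[0,\pi]$ if $j=1$, and $I=[-\frac\pi2,\frac\pi2]$ if $j\ge2$. The \emph{word} of a function on $I$ is the sequence of its successive signs, with zeros ignored. The function \emph{contains} a word if it takes those signs at some increasing sequence of points. We call it \emph{nondegenerate} if its zeros are simple and lie in the interior of $I$. In that case its word is unchanged by $C^1$-small perturbations.

\begin{lemma}\label{lem-sturm}
Let $g=h_1-h_2$, where $h_1$ and $h_2$ solve $(E_0)$.
\begin{enumerate}
\item[(a)] A word contained in $g(\cdot,t)$ is contained in $g(\cdot,t')$ for all $t'<t$.
\item[(b)] If $g(\cdot,t_1)$ has a finite nonempty word, then $g(\cdot,t_0)$ is nondegenerate and has the same word for some $t_0>t_1$.
\item[(c)] If both solutions contract to the origin at time $0$ and $g(\cdot,t_1)$ changes sign at most once, then $g(\cdot,t_1)\equiv0$.
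\end{enumerate}
\end{lemma}

\begin{proof}
Subtract the logarithms of the two equations. Away from the tips we obtain
\begin{equation}\label{eq-g}
g''+g+E\rho[g]=Fg_t,
\end{equation}
where $F\approx r$ and $E\approx(n-1)r/\rho$ by \eqref{eq-radii}. This is a smooth parabolic equation on $\Sp^n$ minus the tips. At the tips, $g''+g=0$.

(a) Let $\phi=e^{Mt}(2+\cos2\theta)$. Near the tips, $\phi''+\phi$ is strictly negative. Moreover, there $\rho[\phi]<0$ if $j=1$, and $E$ is small if $j\ge2$. So for large $M$, $\phi$ is a strict supersolution of \eqref{eq-g} on a given compact time interval.

It follows that $g/\phi$ has no positive local maximum on $I\times(t',t]$, not even at a tip. The same holds for $-g/\phi$. Hence each point at time $t$ where $g\ne0$ is joined to time $t'$ by a path on which $g$ keeps its sign. Paths of opposite signs are disjoint, so they keep their order.

(b) We first record Hopf's lemma at a tip. Suppose that $g\ge0$ on $[0,\theta_1]\times[t',t_0]$, that $g(\theta_1,\cdot)>0$, and that $g(0,t_0)=0$. Then $g'(0,t_0)>0$. Indeed, $g>0$ for $0<\theta\le\theta_1$ and $t>t'$, and
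\[
g''+E(\chi'/\chi)g'-Fg_t\le0 .
\]
Near $\theta=0$ the drift coefficient is nonnegative or bounded. So $\theta+M\theta^2-(t_0-t)$ is a strict subsolution for large $M$ and small $\theta$. A small multiple of it lies below $g$ near $(0,t_0)$, which proves the claim.

Choose points that realize the word at $t_1$. Their signs persist for a short time, during which the word is constant by (a). Hence $g$ has a fixed weak sign between each end of $I$ and the nearest chosen point. For $t>t_1$ it is nonzero there. This follows from the strong maximum principle, and, if the end is a tip, from Hopf's lemma and evenness.

If $j=1$, equation \eqref{eq-g} is smooth between the first and last chosen points, where $g\ne0$. By Angenent's theorem \cite{Ang}, the number of zeros on such an interval is finite and nonincreasing, and it drops at each multiple zero. So all zeros are simple except at isolated times.

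If $j\ge2$, the tip $\theta=0$ lies inside $I$. If $g(0,\cdot)$ does not vanish identically, we pass to a time interval on which it has no zero. Otherwise, choose a half of $I$ and a time for which the word of $g$ on that half is as long as possible. At nearby times $g$ has a fixed weak sign next to $0$ on that half, so $g'(0,t)\ne0$ by Hopf's lemma. In both cases, on a shorter time interval, $g$ has at most one zero in a fixed neighborhood of $0$. This zero is simple, and $g\ne0$ at the ends of the neighborhood. We apply Angenent's theorem on each side.

(c) Suppose that $g(\cdot,t_1)\not\equiv0$, and take $t_0$ from (b). If $g(\cdot,t_0)$ has one sign, say positive, then $h_1(\cdot,t_0+\delta)>h_2(\cdot,t_0)$ for small $\delta>0$. By (a) this ordering persists, which is absurd as $t\to-\delta$.

Otherwise $g(\cdot,t_0)$ changes sign once. A small translation of the first solution along the axis of symmetry adds to $g$ a function $\zeta$ with one sign change. Choose $\zeta$ with the word opposite to that of $g(\cdot,t_0)$. The word of $g+\zeta$ at $t_0$ is that of $g$, but $g+\zeta\to\zeta$ as $t\to0$. This contradicts (a).
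\end{proof}

\begin{theorem}\label{thm-liouville}
For every $\Lambda$, each element of $\X$ equals $AP_t$ for some $A\in G$ with $\tau(A)=1$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-sym} we may assume symmetry. Let $\w$ be the word of $\cos2\theta$ on $I$. It has three letters, and $-\w$ denotes the opposite word. Write the matrix of Lemma \ref{lem-normal} as $D(e^{\alpha_2\lambda(t)}|t|^a,e^{-\alpha_1\lambda(t)}|t|^b)$.

We claim that $\bar h^\lambda-h$ at time $t$ has the word $\w$ if $\lambda\ge\lambda(t)+C_0$, and the word $-\w$ if $\lambda\le\lambda(t)-C_0$. Diagonal maps preserve words, so we may normalize $\Omega_t$. Let $H(p)$ and $\bar H(p)$ be the values of $h$ and $\bar h^\lambda$ at $(p,1)$. Then $c\le H\le C(1+|p|)$ and $|H'|\le C$. In the first case, $\bar H(0)\le c/2$ and $\bar H\ge M|p|$, where $M$ is large if $C_0$ is large. At a zero of $\bar H-H$ we have $|p|\le 2C/M$, and by convexity
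\[
(\operatorname{sgn}p)\,\bar H'(p)\ge\frac{\bar H(p)-\bar H(0)}{|p|}\ge\frac{cM}{4C}>|H'(p)| .
\]
The same holds at $(p,-1)$. So $\bar h^\lambda-h$ has exactly one zero in each quadrant, and it is positive at the tips. This proves the first case. The second follows by exchanging the two bodies.

Define the closed sets
\[
\Gamma_\pm(t)=\{\lambda:\ (\bar h^\lambda-h)(\cdot,t)\text{ does not contain }\mp\w\}.
\]
They increase with $t$, by Lemma \ref{lem-sturm}(a). By the claim, $\lambda_+(t)=\min\Gamma_+(t)$ and $\lambda_-(t)=\max\Gamma_-(t)$ exist and lie within $C_0$ of $\lambda(t)$. The first is nonincreasing and the second is nondecreasing. For $t\le-1$ we get
\[
\lambda_+(-1)\le\lambda_+(t)\le\lambda_-(t)+2C_0\le\lambda_-(-1)+2C_0 .
\]
Hence $\lambda(t)$ is bounded as $t\to-\infty$, and $\lambda_\pm(t)$ have limits $\lambda_\pm^*$. These limits belong to $\Gamma_\pm(t)$ for every $t$.

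The rescalings $\Omega_t\mapsto D(T_i^{-a},T_i^{-b})\Omega_{T_it}$ fix each $P^\lambda_t$. By Lemma \ref{lem-compact}, along some $T_i\to\infty$ the rescaled solutions converge to some $h_\infty\in\X$. The function $g=\bar h^{\lambda_+^*}-h_\infty$ never contains $-\w$.

Suppose that $g(\cdot,t_1)\not\equiv0$. By Lemma \ref{lem-sturm}(c), its word is $\w$. By Lemma \ref{lem-sturm}(b), $g$ is nondegenerate with the word $\w$ at some time $t_0$. Then $\lambda_+^*-\delta\in\Gamma_+(T_it_0)$ for a fixed $\delta>0$ and all large $i$. This contradicts $\lambda_+(T_it_0)\to\lambda_+^*$.

Thus $h_\infty=\bar h^{\lambda_+^*}$, and in the same way $h_\infty=\bar h^{\lambda_-^*}$. So $\lambda_+^*=\lambda_-^*=:\lambda^*$, and $\bar h^{\lambda^*}-h$ contains neither $\w$ nor $-\w$ at any time. It vanishes by Lemma \ref{lem-sturm}(c).
\end{proof}

\section{Eccentricity and asymptotic shape}

We return to the flow. Let $\ell(t)\ge w(t)$ be the semi-axes of the John ellipsoid of $\Omega_t$, and let $\e(t)=w(t)/\ell(t)$. The next result says that large eccentricity is self-reinforcing.

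\begin{theorem}\label{thm-unstable}
There are universal constants $\e_0,\delta_0,\tau_0\in(0,1)$ such that the following holds. If $T-t\le\delta_0T$ and $\e(t)\le\e_0$, then $\e(t')\le\frac12\e(t)$ at the time $t'$ with $T-t'=\tau_0(T-t)$.
\end{theorem}

\begin{proof}
Take solutions and times $t_i$ with $(T_i-t_i)/T_i\to0$, with $\e(t_i)\to0$, and with a fixed $(j,k)$. Normalize each solution by the multiple of $A_{t_i}$ whose time unit is $T_i-t_i$. By Proposition \ref{prop-speed}, Lemma \ref{lem-compact} and Theorem \ref{thm-liouville}, a subsequence converges to $AP_s$, where $|A|+|A^{-1}|$ is universally bounded.

At $s=-\tau_0$ this body has $x$-extent at least $c\tau_0^a$, and volume at most $C\tau_0^{ja+kb}$. For large $i$ we conclude that
\[
\ell(t_i')\ge c\,\tau_0^a\,\ell(t_i),\qquad (\ell^jw^k)(t_i')\le C\tau_0^{ja+kb}(\ell^jw^k)(t_i).
\]
So $\e(t_i')\le C\tau_0^{b-a}\e(t_i)$. Since $b>a$, we can fix $\tau_0$ with $C\tau_0^{b-a}<\frac12$. The theorem follows by contradiction.
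\end{proof}

Now fix an eccentric solution. Iterating Theorem \ref{thm-unstable} and using \eqref{eq-speed}, we find that $(j,k)$ is eventually constant, and that for some $\sigma_0>0$
\begin{equation}\label{eq-eps}
\e(t)\le C(T-t)^{\sigma_0}.
\end{equation}
If $n=1$, the major axes at the times $t$ and $t'$ of Theorem \ref{thm-unstable} form an angle at most $C\e(t)$, because $\Omega_{t'}\subset\Omega_t$ and $\ell(t')\approx\ell(t)$. Summing a geometric series, we see that the major axis converges and is within the angle $C\e(t)$ of its limit. We take the limit as the $x$-axis. For every $n$, we then have near $T$
\begin{equation}\label{eq-parallel}
B_c\subset D(\ell(t),w(t))^{-1}\Omega_t\subset B_C .
\end{equation}

Define $\lambda(t)$ and
\[
D_t=D\big(e^{\alpha_2\lambda(t)}(T-t)^a,\ e^{-\alpha_1\lambda(t)}(T-t)^b\big)
\]
by requiring that $D_t^{-1}\Omega_t$ and $P$ have the same width $h(\frac\pi2)+h(-\frac\pi2)$. The entries of $D_t$ are comparable to $\ell(t)$ and $w(t)$. Let $h^{(t)}(\cdot,s)$ be the support function of $D_t^{-1}\Omega_{T+(T-t)s}$. It solves $(E_\e)$ with $\e\approx\e(t)$. Let $V^{(t)}$ be its speed.

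\begin{proposition}\label{prop-conv}
As $t\to T$, we have $h^{(t)}\to\bar h$ and $V^{(t)}\to\bar V$, locally uniformly on $\Sp^1\times(-\infty,0)$.
\end{proposition}

\begin{proof}
Every subsequential limit is of the form $AP_s$ with $A\in G$ and $\tau(A)=1$. If $n=1$, then by \eqref{eq-parallel} the area of $AP_s$ is comparable to the product of its extents in $x$ and in $y$. So the shear entry $\eta$ of $A$ satisfies $|\eta||s|^{2a}\le C|s|^{a+b}$. Letting $s\to0$ gives $\eta=0$. The condition on the width then gives $A=I$.

By \eqref{eq-harnack}, $V^{(t)}(\cdot,s)$ lies between the backward and forward difference quotients of $-h^{(t)}$, up to factors that tend to $1$. Since $\bar V$ is continuous, the speeds converge too.
\end{proof}

It remains to show that $\lambda(t)$ converges.

\begin{proposition}\label{prop-rate}
There are $\lambda_\infty\in\R$ and $C,\sigma>0$ such that
\[
|\lambda(t)-\lambda_\infty|+\sup|h^{(t)}(\cdot,-1)-\bar h(\cdot,-1)|\le C(T-t)^\sigma .
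\]
\end{proposition}

\begin{proof}
Integrals are taken over $J$, where $J=\Sp^1$ if $n=1$, and $J=I$ if $n\ge2$. Put $\mu=f_0\chi^{n-1}$ and $\|g\|^2=\int g^2\mu\,d\theta$. We use the variable $z=-\log(T-t)$, and set
\[
d(z)=\sup_{-2\le s\le-1}\|h^{(t)}(\cdot,s)-\bar h(\cdot,s)\| .
\]
By Proposition \ref{prop-conv}, $d(z)\to0$, and $\lambda(z')-\lambda(z)\to0$ for bounded $z'-z$. For small $\lambda$ we have $\|\bar h^\lambda-\bar h\|\approx|\lambda|$. So the triangle inequality gives, for large $z$,
\begin{equation}\label{eq-drift}
|\lambda(z')-\lambda(z)|\le C\big(d(z)+d(z')\big)\qquad\text{if }|z'-z|\le\log2 .
\end{equation}

Let $\beta'=\min\{1,\beta\}$, so that $|f_\e-f_0|\le C\e^{\beta'}$. Fix $0<\sigma_1<\sigma_0\beta'/2$. We will show that for some $N$ and all large $z$,
\begin{equation}\label{eq-improve}
d(z)\le\tfrac12\sup_{|z'-z|\le N}d(z')+e^{-\sigma_1z}.
\end{equation}
Since $d$ is bounded, this implies that $d$ decays exponentially. Then $\lambda$ converges exponentially by \eqref{eq-drift}. The uniform bound follows by interpolation, since the support functions are uniformly Lipschitz.

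Suppose that \eqref{eq-improve} fails with $N=i$ at points $z_i\to\infty$. Put $\delta_i=d(z_i)$ and $g_i=(h^{(t_i)}-\bar h)/\delta_i$. By \eqref{eq-eps}, $\e_i^{\beta'}/\delta_i^2\to0$. Using the homogeneous extension of $g_i$, define
\[
\Phi_i(\xi,z)=g_i\big(D(e^{az},e^{bz})\xi,\,-e^{-z}\big).
\]
By \eqref{eq-drift}, $\|\Phi_i(\cdot,z)\|\le C(1+|z|)$ on any fixed interval of $z$, for large $i$.

\smallskip
\emph{Step 1: compactness.} We work on a compact interval of $s$ and drop the index $i$. Write $(E_\e)$ as $rR^{n-1}=f_\e\chi^{n-1}V^{-m}$. Let the subscript $\vartheta$ refer to $\bar h+\vartheta\delta g$, $0\le\vartheta\le1$. Subtracting the two equations gives
\begin{equation}\label{eq-M}
\mathcal Mg:=(\omega g')'+\tilde\omega g=Fg_s+O(\e^{\beta'}/\delta),
\end{equation}
where now $F\approx\mu$, and
\[
\omega=\int_0^1R_\vartheta^{n-1}d\vartheta,\qquad
\tilde\omega=\int_0^1R_\vartheta^{n-1}\Big(1+(n-1)\frac{r_\vartheta}{\rho_\vartheta}\Big)d\vartheta .
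\]
By \eqref{eq-radii}, $\mu\le C\omega$ and $\tilde\omega\le C\omega$.

We also have $\omega_s\le C\omega$. Indeed, $R^n$ is the integral of $f_\e V^{-m}\,d(\chi^n)$ from the axis, so $R_s\le CR$ by \eqref{eq-harnack}. The same bound holds for $\bar R$ by self-similarity and \eqref{eq-radii}.

Fix a smooth function $\psi>0$ with the symmetries of $P$ that equals $|\cos\theta|$ near the tips. There $\psi''+\psi=0$; moreover $\rho[\psi]=0$ if $j=1$, and $r_\vartheta\le Cf_\e$ if $j\ge2$. Hence $|\mathcal M\psi|\le Cf_\e\chi^{n-1}$. The function $v=g/\psi$ satisfies $|v|+|v_s|\le C/\delta$, and therefore
\[
(\omega\psi^2v')'=F\psi^2v_s+O(\mu|v|)+O(\e^{\beta'}/\delta).
\]
Let $Q=\int\omega\psi^2v'^2$ and $Y=\int F\psi^2v_s^2$. Testing with $v$ and with $v_s$, and using $\|v\|\le C$, we obtain
\[
Q\le C+C\sqrt Y,\qquad \frac{dQ}{ds}\le CQ-2Y+C\sqrt Y+C\le C-Y .
\]
Thus $dQ/ds\le C-cQ^2$. It follows that $Q$ and $\int Y\,ds$ are locally bounded.

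For $n\ge2$, $\omega$ increases with the distance from the axis. So for every $n$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-point}
\omega v^2\le C(Q+\|v\|^2).
\end{equation}
Hence a subsequence of $g_i$ converges in the norm $\|\cdot\|$, locally uniformly in $s$, to a function $g\not\equiv0$. By interior parabolic estimates, the convergence is locally uniform away from the tips. In particular,
\begin{equation}\label{eq-gauge}
g(\tfrac\pi2,-1)+g(-\tfrac\pi2,-1)=0 .
\end{equation}
The bounds above allow us to pass to the limit in \eqref{eq-M} against Lipschitz test functions. We get $\mathcal M_0g=F_0g_s$, where $\mathcal M_0$ has the coefficients of $\bar h$, $\omega_0=\bar R^{n-1}$, and $F_0=m\mu\bar V^{-m-1}$.

\smallskip
\emph{Step 2: the linear equation.} By self-similarity, $\Phi=\lim\Phi_i$ solves $\Phi_z=\mathcal L\Phi$ for $z\in\R$, where
\[
\mathcal L\Phi=F_0^{-1}\mathcal M_0\Phi+(b-a)\sin\theta\cos\theta\,\Phi'+(a\cos^2\theta+b\sin^2\theta)\Phi .
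\]
Here the coefficients are evaluated at $s=-1$. Define $\Theta$ by
\[
\Theta'=(b-a)(F_0/\omega_0)\sin\theta\cos\theta .
\]
It is bounded, and it is periodic by symmetry. The operator $\mathcal L$ is self-adjoint in $L^2(F_0e^\Theta d\theta)$, with form domain
\[
\mathcal H=\Big\{\Phi:\ \int(\omega_0\Phi'^2+\mu\Phi^2)<\infty\Big\}.
\]
Lipschitz functions are dense in $\mathcal H$, as one sees by making $\Phi$ constant near the axis. By \eqref{eq-point}, $\mathcal H$ embeds compactly in $L^2(\omega_0\,d\theta)$, so the spectrum is discrete. Each coefficient of $\Phi$ in an eigenbasis is an exponential in $z$. Since $\|\Phi\|\le C(1+|z|)$ on $\R$, $\Phi$ is a constant element of $\ker\mathcal L$.

Differentiating $\bar h^\lambda$ in $\lambda$ shows that
\[
Z=\alpha_2\bar x\cos\theta-\alpha_1\bar y\sin\theta
\]
solves the ordinary differential equation $\mathcal LZ=0$. It has exactly one zero in each quadrant, because $\bar x\cot\theta$ decreases and $\bar y$ increases on $(0,\frac\pi2)$. We claim that $\ker\mathcal L\subset\R Z$.

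Let $n\ge2$, and let $Z_1$ be an independent solution. The Wronskian identity gives $|(Z_1/Z)'|\approx1/\omega_0$ near the axis. Since $\int\omega_0^{-1}=\infty$, we have $Z_1\notin\mathcal H$.

Let $n=1$. The differential equation is then regular on $\Sp^1$. If the kernel were two-dimensional, it would contain an odd function $Z_1\not\equiv0$, which vanishes at $0$ and $\pi$. By Sturm's separation theorem, $Z_1$ has exactly one zero in $(0,\pi)$. On the other hand, differentiating the shears of $P_t$ shows that $\bar x\sin\theta$ is an eigenfunction of $\mathcal L$ with eigenvalue $b-a\ne0$. It also vanishes at $0$ and $\pi$, and has exactly one zero in between. Dirichlet eigenfunctions with different eigenvalues have different numbers of zeros, so this is impossible.

Thus $\Phi$ is a multiple of $Z$. Since $Z(\pm\frac\pi2)<0$, \eqref{eq-gauge} gives $\Phi=0$. This contradicts $g\not\equiv0$ and proves \eqref{eq-improve}.
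\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm-profile}]
Existence is Lemma \ref{lem-exist}. The inequalities follow from $a<b$ and $\alpha_1+\alpha_2=1+n\alpha$. Any other solution gives an element of some $\X$, which equals $AP_t$ by Theorem \ref{thm-liouville}. So it has the same exponents. The symmetry and the choice of the unit ball force $A=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part (a) is Proposition \ref{prop-rate}, with $L=e^{\alpha_2\lambda_\infty}$.

For (b), write $D_t=D(\ell_t,w_t)$. By \eqref{eq-affine} and homogeneity,
\[
\frac{T-t}{\ell_t}\,V(\theta,t)=V^{(t)}\Big(\big(\cos\theta,\tfrac{w_t}{\ell_t}\sin\theta\big),-1\Big).
\]
By Proposition \ref{prop-conv} and \eqref{eq-barV}, the right side converges uniformly to $a|\cos\theta|$. Since $\ell_t/(T-t)^a\to L$, this gives (b).

For (c), consider the tip $\theta=0$. By (b), the Gauss curvature of the dilated hypersurfaces converges to $\cos^m\theta$, locally uniformly for $|\theta|<\frac\pi2$. We have $(y^n)'=K^{-1}(\sin^n\theta)'$ and $x'=-y'\tan\theta$. So the meridians and the principal radii converge to those of the rotationally symmetric hypersurface with $K^\alpha=\cos\theta$. This hypersurface is an entire graph, since $m>2$. The other tip is treated in the same way.
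\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-open}]
The ratio of the inradius to the circumradius is comparable to $\e(t)$, and one implication is clear. For the other, we may restart the flow and assume that $\e(0)$ is small. Let $t_*=(1-\min\{\delta_0,\frac14\})T$. By Proposition \ref{prop-speed},
\[
\tau(t_*)\ge cT\ge c\,\tau(0).
\]
Since $\Omega_{t_*}\subset\Omega_0$, the two John ellipsoids have comparable semi-axes. Hence $\e(t_*)\le C\e(0)\le\e_0$ if $\e_1$ is small. By Theorem \ref{thm-unstable}, the solution is eccentric. Openness follows because the solution at a fixed time depends continuously on the initial body, by comparison with dilated solutions.
\end{proof}

\end{document}
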